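\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cQ}{\mathcal Q}

\title{The thermodynamic limit of the Kolmogorov--Sinai entropy\\
for typical Klein--Gordon chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a periodic Klein--Gordon chain of $N$ particles, modified by an
arbitrarily small interaction which is smooth, time independent, translation
invariant and of short range. For almost every such interaction, at any
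coupling and temperature, the Kolmogorov--Sinai entropy per particle
converges as $N\to\infty$, and the limits of large time and large volume
commute. This follows from a rate of convergence, uniform in $N$, for the
finite time entropy. At small coupling we obtain sets of chains of positive
measure whose entropy is proportional to $N$.
\end{abstract}

\section{Introduction and statement of the results}

Paleari and Penati \cite{PP} constructed a resonant normal form, with
estimates independent of $N$, for the Klein--Gordon chain
\begin{equation}\label{KG}
H_{\rm KG}=\frac12\sum_{j\in\ZZ_N}\bigl[p_j^2+q_j^2+a(q_{j+1}-q_j)^2\bigr]
+\frac14\sum_{j\in\ZZ_N}q_j^4 .
\end{equation}
Their work belongs to a program \cite{CM,GPP} which asks how much ordered
motion survives in the thermodynamic limit. Normal forms give an answer for
long but finite times. For infinite times, the quantity that separates order
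from chaos is the Kolmogorov--Sinai entropy of the Gibbs measure, that is,
the mean sum of the positive Lyapunov exponents. Write it as $Nh_N$. Does
$h_N$ have a limit, and can this limit be positive?

Both are expected, following Ruelle \cite{Ru} and the computations of Livi,
Politi and Ruffo \cite{LPR}. Limits of this kind are known for some products
of independent random matrices \cite{Ne}. For interacting particles, Sinai
\cite{Si} obtained a limiting spectrum by sending the volume to infinity
\emph{before} the time. The definition of $h_N$ requires the opposite order,
and the problem is whether the two agree; see \cite{TK}, and \cite{Kn} for a
related question. We solve this problem for typical chains near \eqref{KG}.
In short form (see Theorem~\ref{main}, Corollary~\ref{limit} and
Theorem~\ref{chaos}), the result is the following.

\medskip
\noindent{\bf Theorem }{\itshape There is a probability measure on smooth,
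translation invariant, exponentially decaying interactions $\Psi$ with the
following property. Fix $a\ge0$ and any sufficiently small $\eps>0$. For
almost every $\Psi$, and at every temperature, the entropy per particle $h_N$
of $H_{\rm KG}+\eps\Psi$ converges to the value $h$ obtained by taking the
limits in Sinai's order. The sum of the positive Lyapunov exponents of a
Gibbs distributed orbit, divided by $N$, converges in mean to $h$.

This remains true after adding a fixed small interaction $W$ of finite range.
For suitable $W$, as small as we like in $C^3$, one has $h>0$ with probability
close to one when $a$ is small and $\eps$ is any fixed power $a^M$, $M\ge1$.}
\medskip

The interaction is drawn once, and is the same at all sites and for all $N$.
The motion is deterministic and autonomous. We assume neither hyperbolicity
nor ergodicity. When $h>0$, the orbits with vanishing exponents, which
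include all KAM tori, have Gibbs measure tending to zero.

The obstacle is that expansion gained during a long time may be cancelled
later. This is already the main difficulty for area preserving maps. There,
positive entropy was obtained by special perturbations \cite{BT}, by noise
renewed at each step \cite{BXY}, and recently for the standard map itself at
large parameter \cite{OA,Sl}. As in the last two papers, we bound the loss of
growth at each doubling of the time. Here the bound must be uniform in the
dimension, and a change of $\Psi$ acts at all sites and all times.

We look for local configurations which occur only once in a large region of
space-time. At such places $\Psi$ can rotate the tangent vectors without
changing the rest of the orbit, and this prevents cancellation. Where such
configurations are missing, the orbit has a short description, and a volume
estimate shows that there is little growth to lose.

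Several ingredients have precedents. Perturbing at points with few returns is
the method of \cite{KH}; see also \cite{DK}. Varying separately the image
point and the derivative of a local random perturbation is used in
\cite{TL}. Our bound on cancellations is of Wegner type \cite{We}, and the
short description is a dictionary code in the spirit of \cite{ZL}. The volume
estimate is a version of Yomdin's \cite{Yo,Ko}, which we prove with constants
suited to large dimension.

Section~\ref{s:setting} defines the interactions and the entropy.
Section~\ref{s:results} states the results, and Section~\ref{s:chaos} applies
them at small coupling. The main proof is in Section~\ref{s:proof}. Three
technical proofs are left to the Appendix.

\section{Extensive Hamiltonians and their entropy}\label{s:setting}

\subsection{Cyclic symmetry and interaction range}

We use a smooth version of the seeds of \cite{GPP,PP}. Let $N\ge3$, let
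$z_j=(q_j,p_j)$, let $\tau$ be the cyclic shift, and let $d(i,j)$ be the
distance in $\ZZ_N$. Put
$I_R=\{-\lfloor R/2\rfloor,\dots,\lceil R/2\rceil-1\}$. A \emph{seed} is a
sequence $f=(f_R)_{R\ge1}$, where $f_R$ is a smooth function of
$(z_i)_{i\in I_R}$. We set
\[
f^\oplus=\sum_{R\le N}\sum_{j\in\ZZ_N}f_R\circ\tau^j,\qquad
\|f\|_k=\sum_R Re^R\sup_z\sum_{i_1,\dots,i_k}
|\partial_{i_1}\cdots\partial_{i_k}f_R(z)| .
\]
For $k\ge2$, the number $\|f\|_k$ bounds the Euclidean operator norm of
$D^kf^\oplus$, for every $N$. A seed $W$ is \emph{admissible} if it has finitely
many components, $\|W\|_k\le1/8$ for $0\le k\le3$, and
$\|W\|_k\le(Ck)^{Ck}$ for some $C$ and all $k\ge1$. The main case is $W=0$.

\subsection{Typical interactions}

Fix a smooth $\chi:\RR\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in
$[-2,2]$, with $|\chi^{(k)}|\le(Ck^2)^k$. For a vector $u$ write
$\chi(u)=\prod_i\chi(u_i)$. Consider the indices $\alpha=(R,b,\ell,c,Q)$, where
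$1\le b\le R$ and $\ell\ge1$ are integers, $c\in e^{-\ell}\ZZ^{2b}$ satisfies
$|c|_\infty\le\ell$, and $Q$ is a monomial of degree at most two in $z_{I_R}$.
Define
\begin{equation}\label{Psi}
\Psi_\omega=\sum_\alpha\omega_\alpha\,e^{-10R-\ell\log^{20}\ell}\;
Q(z)\,\chi(z_{I_R}/\ell)\,\chi\bigl(e^\ell(z_{I_b}-c)\bigr),
\end{equation}
where the term $\alpha$ belongs to the component $R$, and the $\omega_\alpha$
are independent and uniform in $[-1,1]$.

For given $R,b,\ell$, at most $16^b$ centers $c$ contribute at any point. The
derivatives of order $k\ge1$ of one product $Q\chi\chi$ have sum at most
$\ell^2(CRk^2e^\ell)^k$. Hence, for every $\omega$,
\begin{equation}\label{smooth}
\|\Psi_\omega\|_k\le(Ck)^{Ck}\sum_\ell\ell^2e^{\ell(k-\log^{20}\ell)}
\le\exp\bigl(Ck\,e^{(k+1)^{1/20}}\bigr),
\end{equation}
and $\|\Psi_\omega\|_0\le C$. Fix $\eps_0>0$ such that
$\eps_0\|\Psi_\omega\|_k\le1/8$ for $k\le3$ and all $\omega$. Our Hamiltonian
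is
\begin{equation}\label{H}
H=H_{\rm KG}+W^\oplus+\eps\Psi_\omega^\oplus,\qquad0<\eps\le\eps_0 .
\end{equation}
Its Hessian is at least $3/4$. We denote by $v=J\nabla H$ its vector field,
by $\Phi^t$ its flow, and by $\mu=Z^{-1}e^{-\beta H}dz$ its Gibbs measure.

Throughout, $0\le a\le a_0$ and $\beta$ lies in a compact interval
$\cB\subset(0,\infty)$. Unless otherwise stated, the constants $C$ and $c_0$
depend only on $a_0$, $\cB$ and $W$.

\subsection{Entropy}

For a matrix $M$ with singular values $\sigma_i$, let
$S(M)=\sum_i\log^+\sigma_i$. We factor out the directions of the flow and of
the energy. Away from the unique equilibrium, put
$V_x=\{v(x),Jv(x)\}^\perp\simeq\ker dH/\RR v$. The derivative $M=D\Phi^t(x)$
induces a symplectic map $\widehat M:V_x\to V_{\Phi^tx}$, and these maps form a
cocycle. We have
\begin{equation}\label{hat}
S(\widehat M)=\log\|{\wedge^{N-1}}\widehat M\|=S(\widehat M^{-1}),\qquad
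0\le S(M)-S(\widehat M)\le4\log\|M\|,
\end{equation}
where the inequalities follow from the interlacing of singular values. Along
an orbit, let $S(s,t)$ be the value of $S(\widehat M)$ between the times $s$
and $t$. It is symmetric and satisfies the triangle inequality. The
variational equation gives
\begin{equation}\label{crude}
S(s,t)\le C\int_s^t\sum_j\bigl(1+q_j(u)^2\bigr)\,du\qquad(s\le t).
\end{equation}
Define
\[
h_{N,T}=\frac{\mu(S(0,T))}{NT},\qquad
h_N=\lim_{T\to\infty}h_{N,T}=\inf_{T\ge1}h_{N,T}.
\]
By the theorems of Kingman and Oseledets, $S(0,T)/T$ converges almost
everywhere to the sum $\Sigma_N$ of the positive Lyapunov exponents, and
$Nh_N=\mu(\Sigma_N)$. Pesin's formula \cite{Pe} states that the entropy of a
smooth measure invariant under a $C^2$ diffeomorphism of a compact manifold
is the integral of this sum. Applied to each energy surface, it shows that
$Nh_N$ is the Kolmogorov--Sinai entropy of $(\Phi^1,\mu)$.

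\subsection{Estimates for finite times}

For $L\ge1$, the \emph{truncated flow} is obtained by replacing $q_j^4$ with
$q_j^4\chi(q_j/2L)$. It agrees with $\Phi^t$ near orbits on which
$\max_j|z_j|\le L$. Gronwall's inequality in weighted norms shows that it
satisfies, with $\Lambda=CL^2$,
\begin{equation}\label{cone}
\|D\Phi^t\|\le e^{\Lambda|t|},\qquad
\Bigl|\frac{\partial z_i(t)}{\partial z_j}\Bigr|\le e^{\Lambda|t|-d(i,j)},\qquad
\Bigl|\frac{\partial^2z_i(t)}{\partial z_j\partial z_k}\Bigr|
\le e^{3\Lambda|t|-d(i,k)} .
\end{equation}
The next two statements hold for every $\omega$. They are proved in the
Appendix.

\begin{lemma}\label{gibbs}
(i) The density of $\mu$ is at most $C^N$, and $\mu(e^{c_0|z_j|^2})\le C$. For
$T\ge1$, the probability that $|z_j(t)|>L$ for some $j$ and some $|t|\le T$ is
at most $CNTe^{-c_0L^2/2}$.

(ii) If $f,g$ are Lipschitz, with $|\nabla_if|\le Ke^{-d(i,j)}$ and
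$|\nabla_ig|\le Ke^{-d(i,j')}$ for all $i$, then
$|\operatorname{Cov}_\mu(f,g)|\le CK^2e^{-c_0d(j,j')}$.
\end{lemma}

\begin{proposition}\label{finite}
For $1\le T\le N\le N'$ one has
$|h_{N,T}-h_{N',T}|\le C(\log N)^6\sqrt{T/N}$. For fixed $T$, one has
$\mu\bigl|S(0,T)/(NT)-h_{N,T}\bigr|\to0$ as $N\to\infty$.
\end{proposition}

\section{Results}\label{s:results}

\subsection{Uniform convergence and the thermodynamic limit}

\begin{theorem}\label{main}
Fix $a_0$, $\cB$ and an admissible $W$. There are $C$ and $T_0$ with the
following property. Let $0\le a\le a_0$, let $T\ge T_0$ be an integer, and
suppose that $\exp(-e^{\sqrt{\log T}})\le\eps\le\eps_0$. Then, with probability
at least $1-T^{-2}$ in $\omega$,
\begin{equation}\label{rate}
0\le h_{N,T}-h_N\le\frac C{\log^2T}\qquad
\text{for all }N\ge3\text{ and all }\beta\in\cB .
\end{equation}
\end{theorem}

\begin{corollary}\label{limit}
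Fix $a\ge0$, an admissible $W$ and $0<\eps\le\eps_0$. For almost every
$\omega$, the following holds for all $\beta>0$.
\begin{enumerate}
\item[(i)] The two iterated limits exist and agree:
\[
h:=\lim_{N\to\infty}\lim_{T\to\infty}h_{N,T}
=\lim_{T\to\infty}\lim_{N\to\infty}h_{N,T}.
\]
Moreover $h_N=h+O(\log^{-2}N)$, and $h$ is continuous in $\beta$.
\item[(ii)] $\mu\bigl|\Sigma_N/N-h\bigr|\to0$. In particular, if $h>0$, the
Gibbs measure of the set of orbits with no positive exponent tends to zero.
\end{enumerate}
\end{corollary}

\subsection{Some remarks}

Subadditivity gives only upper bounds on the entropy. Estimate \eqref{rate}
turns a computation at one finite time into a lower bound, valid for infinite
time and for all $N$. We use it in this way in the next section.

Statement (ii) says that almost all of the Gibbs measure is carried by orbits
with nearly the same entropy per particle. The finite chains need not be
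ergodic.

Three questions are left open. We do not treat $\eps=0$, that is, the
polynomial \eqref{KG} itself. We treat the sum of the positive exponents, and
not their whole distribution. Finally, we prove $h>0$ only for suitable
$W\ne0$.

\section{Extensive chaos at small coupling}\label{s:chaos}

\begin{theorem}\label{chaos}
For every $\eta>0$ there is an admissible seed $W$ of range four, with
$\|W\|_k\le\eta$ for $k\le3$, which has the following property. For every
$\cB$ there is $h_*>0$ such that, for every fixed $M\ge1$ and $\eps=a^M$, the
probability that $h\ge h_*$ for all $\beta\in\cB$ tends to one as
$a\downarrow0$.
\end{theorem}

For $a=\eps=0$ the chain constructed below contains isolated chaotic
clusters. For $a>0$ these exchange energy with their neighbors, and we can
follow them only for a finite time. Theorem~\ref{main} covers all later
times.

\subsection{Construction of the interaction}

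We take $W=W_1+W_4$. Let $W_1=-\frac14q_0^4\chi(q_0/\varrho)$ with $\varrho$
small, so that $\|W_1\|_k\le C\varrho$ for $k\le3$. The one-site energy
$E_0(z)=\frac12|z|^2+\frac14q^4(1-\chi(q/\varrho))$ is strictly convex, and is
harmonic for $|z|\le\varrho$.

Choose disjoint closed intervals $\Delta_0,\dots,\Delta_3$ in
$(0,\varrho^2/2)$. Four consecutive sites form a \emph{cluster} if their
energies lie in $\Delta_0,\dots,\Delta_3$, in this order. Distinct clusters
cannot overlap. Let $(A_k,\vartheta_k)$ be the harmonic action-angle variables
of a cluster. Canonical coordinates are given by $A=\sum A_k$, by
$\vartheta_0$, and by the six variables
$(A_k,\vartheta_k-\vartheta_0)_{k=1,2,3}$. The energy of the four oscillators
is $A$.

Let $\Gamma\subset\RR^3$ be a small closed analytic surface of genus two, with
an analytic metric of curvature $-1$. The cotangent lift of a tubular
neighborhood of $\Gamma$, followed by a translation, identifies the set of
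small $(\sigma,u)\in T^*\Gamma\times\RR^2$ symplectically with an open set of
the six variables. Put
\[
W_4=F(A,|\sigma|,|u|^2).
\]
Here $F\not\equiv0$ is a small Gevrey function, supported in a small box on
which $|\sigma|,|u|>0$ and each $A_k$ is interior to $\Delta_k$. Extend $W_4$
by zero. Then $W$ is admissible and as small as required.

Let $\mathcal O$ be the set defined by a slightly larger box. On $\mathcal O$,
the Hamiltonian $A+F$ conserves $A$, $|\sigma|$ and $|u|^2$. It rotates
$\vartheta_0$ and $\arg u$, and moves $\sigma$ along the geodesic flow with the
constant speed $\lambda=\partial F/\partial|\sigma|$. Use the frame formed by
the two horocycle fields, the three Hamiltonian fields of the integrals, and
the three coordinate fields along which the integrals vary. In this frame
the variational equation has the matrix
\begin{equation}\label{frame}
\operatorname{diag}(\lambda,-\lambda,0,\dots,0)+\mathcal N,
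\end{equation}
where $\mathcal N$ only maps variations of the integrals to their Hamiltonian
directions. A free site has the same structure without the hyperbolic part,
in the frame $(J\nabla E_0,\nabla E_0/|\nabla E_0|^2)$.

\subsection{Proof of Theorem \ref{chaos}}

Let $T=\lfloor a^{-1/C_1}\rfloor$ and $N=T^2$, where $C_1$ is a large constant.
With Gibbs probability tending to one, $|z_j(t)|\le\log T$ on $[0,T]$ and
$|z_j(0)|\ge T^{-2}$, for all $j$. This follows from Lemma~\ref{gibbs} and from
the fact that, on the first event, the conditional density of one site is at
most $C\log^6T$. We work on this event.

Treat as units the clusters which initially lie in $\mathcal O$, and call the
other sites free. Until another quadruple reaches the support of $W_4$, the
integrals of the units, the energies of the free sites, and the relative
phases of free sites with energies near the $\Delta_k$ change by at most
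$aT^C$. Suppose that another quadruple reaches that support for the first
time before $T$. Its energies lie in the $\Delta_k$, so it is disjoint from
the units. It then started within $aT^C$ of the support, hence in
$\mathcal O$. This is a contradiction.

Thus the above frames can be used on $[0,T]$. They are bounded by $T^C$,
together with their inverses and derivatives. In them, the true variational
equation differs by $O(aT^C)$ from the direct sum of the matrices
\eqref{frame}, with each $\lambda$ frozen at its initial value. Rescale the
directions of the integrals by a power of $T$, so that
$\|\mathcal N\|\le T^{-3}$. For $C_1$ large the equation becomes
$\dot\xi=(\mathsf D+\mathsf R(t))\xi$, where $\mathsf D$ is constant and
diagonal and $\|\mathsf R\|\le T^{-2}$.

The span of the expanding coordinates evolves as a graph over these
coordinates. Its slope $s$ satisfies $\dot s\le T^{-2}(1+s)^2$, so $s\le1$ on
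$[0,T]$. Its volume therefore grows at least by the factor
$\exp(T\sum|\lambda|-CN/T)$. Returning to Euclidean coordinates and using
\eqref{hat}, we obtain
\[
S(0,T)\ge T\sum_{\text{units}}|\lambda|-CN\log T .
\]
When the two neighbors of a quadruple are bounded, its conditional density is
bounded below on bounded sets, uniformly in $N$, $\omega$ and $a\le1$. Hence
$\mu(\sum|\lambda|)\ge3h_*N$ for some $h_*>0$. Since $\sum|\lambda|\le CN$, we
get $h_{N,T}\ge2h_*$ for small $a$ and every $\omega$.
Proposition~\ref{finite} and Theorem~\ref{main} now give $h\ge h_*$, with
probability at least $1-T^{-2}$. \qed

\section{Proof of Theorem \ref{main} and of Corollary \ref{limit}}
\label{s:proof}

We compare the times $n$ and $2n$, for a large integer $n$. Set
\[
\begin{gathered}
L=\lceil\log n\rceil,\qquad\nu=\lceil e^{\sqrt{\log n}}\rceil,\qquad
\kappa=e^{-L^2},\qquad\rho=e^{-L^3\nu},\\
b=\min(N,L^{10}),\qquad R_n=\lfloor n/\nu\rfloor,\qquad
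m=\nu\lfloor n\nu^{-11}\rfloor .
\end{gathered}
\]
The number $\nu$ is larger than every power of $L$ and smaller than every
power of $n$. Until Subsection~\ref{s:end} we assume that $3\le N\le n\nu$ and
$\eps\ge e^{-\nu}$. Let $\mathbf P$ be the joint law of $\omega$ and of a Gibbs
distributed initial point. A quantity is \emph{negligible} if it is smaller
than every negative power of $n$, uniformly in the parameters.

\subsection{Regular orbits and passages}

A state is \emph{regular} if $|z_j|\le L$, $|v_j|\ge\kappa$ and
$|z_i-z_j|\ge\kappa$ for all $i\ne j$. An orbit is regular if its states are
regular for $|t|\le4n$.

Where $\max|z_j|\le L$, we have $|\dot z_j|\le CL^3$ and $|\ddot z_j|\le CL^5$,
and the conditional density of $z_j$ given the other sites is at most $CL^6$.
By convexity, $z_j\mapsto v_j$ is injective with Jacobian at least $1/2$. Thus
\begin{equation}\label{slow}
\mu\bigl(\max_k|z_k|\le L,\ |v_j|\le s\bigr)\le CL^6s^2,
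\end{equation}
and likewise with $z_i-z_j$ in place of $v_j$. Apply this with $s=2\kappa$ on
a time grid of step $\kappa L^{-6}$, and use Lemma~\ref{gibbs}. It follows that
irregular orbits have negligible measure, for every $\omega$.

The \emph{window} at $j$ is $w_j=(z_{j+i})_{i\in I_b}\in\RR^{2b}$. We measure
windows in the supremum norm. If two windows of regular states are within
$Ce^{-\nu}$ of each other, then
\begin{equation}\label{vel}
\text{the velocities of their central sites differ by at most }\kappa/100 .
\end{equation}
Indeed, the sites outside the window, if there are any, contribute at most
$CL^3e^{-b/2}$.

Let $\eta\le e^{-\nu}$ and $w\in\RR^{2b}$. An \emph{$\eta$-visit} to $w$ is a
pair $(j,t)$ with $|w_j(t)-w|\le\eta$. On a regular orbit, two visits whose
times differ by at most $\kappa^2$ have the same site, by the separation of the
$z_j$. Their times then differ by at most $C\eta/\kappa$, by the lower bound on
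the speed. So this is an equivalence relation among visits. Its classes are
called \emph{$\eta$-passages}. They are totally ordered in time.

\subsection{Varying the Hamiltonian in a few cells}\label{s:kick}

In this and the next two subsections, $O(\cdot)$ allows a factor $e^{CL^2}$.

Fix integers $\nu\le\ell\le n$ and $b\le R\le\min(N,n)$, and a set of sites
$\cJ$. Put
\[
\delta=e^{-\ell},\qquad t_*=\delta\kappa^{-2},\qquad
\theta=e^{-10R-L^{21}\ell}.
\]
Let $x$ be a regular state and $v=v(x)$. For $j\in\cJ$, let $c_j$ be a point
of $\delta\ZZ^{2b}$ nearest to $w_j(x+t_*v)$, and let
$\chi_j(z)=\chi((w_j(z)-c_j)/\delta)$. Let $\Pi_j$ be the orthogonal
projection onto the vectors supported in $j+I_R$ and orthogonal to $v$. For
$\xi\in\RR^{2N}$ with $|\xi|\le\theta\delta^{3/2}$, and for $|s|\le\theta$,
consider
\begin{equation}\label{G}
\sum_{j\in\cJ}\chi(z_{j+I_R}/\ell)\,\chi_j(z)
\Bigl[\langle\xi,\Pi_j(z-x)\rangle+\frac s2|\Pi_j(z-x)|^2\Bigr].
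\end{equation}
Let $G$ be the sum of all cyclic translates of \eqref{G}. It is supported in
\[
U=\{z:\ |w_i(z)-c_j|\le2\delta\text{ for some }i\in\ZZ_N,\ j\in\cJ\}.
\]
Since $x$ is regular and $t_*\kappa\gg\delta$, we have $x\notin U$.

Adding $G$ to $H$ shifts some of the coefficients $\omega_\alpha$ with the
given $R,b,\ell$, each by at most $e^{-L^{11}\ell}$. Let $\Omega_n$ be the
event that $|\omega_\alpha|\le1-e^{-L^{11}\ell}$ for all indices with our value
of $b$, with $R\le n$ and with $\nu\le\ell\le n$. For each $\ell$ there are at
most $n^C(3\ell e^\ell)^{2b}$ such indices. So the complement of $\Omega_n$ is
negligible.

\begin{lemma}\label{slide}
Let $\cE$ be an event on which $\omega\in\Omega_n$ and $x$ is regular. Choose
$(\xi,s)$ at random, with a law depending only on $(x,v)$. Suppose that, for
every $\omega$ and every regular $x$, the pair $(H+G,x)$ belongs to $\cE$ with
probability at most $p$. Then $\mathbf P(\cE)\le2p$.
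\end{lemma}

\begin{proof}
Fix $x$, a family of centers $(c_j)$ for which $x\notin U$, and all the
coefficients except those with indices $(R,b,\ell,c_j,Q)$. Call the latter
$\omega'$. Neither $H(x)$ nor $v$ depends on $\omega'$. Hence neither do the
regularity of $x$, the centers selected by the construction, or the law of
the shift $\Theta$ of $\omega'$ produced by $G$. The conditional density of
$\omega'$ is proportional to $1/Z(\omega')$. Since $\sup|G|\le n^C\theta$, the
shift changes $Z$ by a factor at most $2$. The definition of $\Omega_n$ allows
a translation of the variable, which gives
\[
\int\frac{1_\cE(\omega')}{Z(\omega')}\,d\omega'
\le2\int\frac{1_\cE(\omega'+\Theta)}{Z(\omega')}\,d\omega',
\]
both integrals being over the cube. Average over $\Theta$, integrate the
fixed variables, and sum over the selected families of centers.
\end{proof}

Let $y$ be the image of $x$ under the flow of $H+G$ at time $2t_*$, and let
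$K$ be the derivative of this flow at $x$. Write $y_0,K_0$ for their values at
$G=0$. Put
\[
\cQ=\sum_{j\in\cJ}m_j\Pi_j,\qquad
m_j=\int_0^{2t_*}\chi_j(x+tv)\,dt\ge\delta L^{-4}.
\]

\begin{lemma}\label{kick}
We have $y\notin U$, $H(y)=H(x)$, and
\[
\partial_\xi y=J\cQ+O(\delta^2),\qquad\partial_sy=O(\delta^3),\qquad
K=K_0\bigl(1+sJ\cQ+O(\theta\delta^{3/2})\bigr).
\]
\end{lemma}

\begin{proof}
On $[0,2t_*]$ the orbit is $z(t)=x+tv+O(\delta^2)$. By the separation of the
sites, the nontrivial translates of \eqref{G} vanish near it. Both endpoints
are outside $U$, so conservation of $H+G$ gives $H(y)=H(x)$.

Since $\Pi_jv=0$, we have $\Pi_j(z(t)-x)=O(\delta^2)$. Also
$\nabla^k\chi_j=O(\delta^{-k})$ for $k=1,2$, and the first cutoff in \eqref{G}
equals one. Put $\cQ(t)=\sum_j\chi_j(x+tv)\Pi_j$. Along the orbit,
\[
\partial_\xi\nabla G=\cQ(t)+O(\delta),\qquad
\partial_s\nabla G=O(\delta^2),\qquad
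\nabla^2G=s\cQ(t)+O(\theta\delta^{1/2}).
\]
The time interval has length $O(\delta)$, and the linearized flow on it is
$1+O(\delta)$. Duhamel's formula gives the first two estimates. It also shows
that $G$ displaces the orbit by $O(\theta\delta^{5/2})$, which changes
$\nabla^2H$ by the same order. The third estimate follows.
\end{proof}

\subsection{Very close passages come in large numbers}

\begin{lemma}\label{double}
Outside a $\mathbf P$-negligible event, a regular orbit has the following
property, for every $w$ and every integer $\ell\in[\nu,n^{1/4}]$. Between any
two $e^{-L^{23}\ell}$-passages to $w$ in $[-3n,3n]$ there is an
$e^{-\ell}$-passage which contains neither of them.
\end{lemma}

\begin{proof}
Suppose that this fails for two visits $(i,t_1)$ and $(j,t_2)$, with
$t_1<t_2$. Let $\eta=e^{-L^{22}\ell}$. After moving the two times to the grid
$\eta\ZZ$, we have
\begin{equation}\label{close}
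|w_i(t_1)-w_j(t_2)|\le L^4\eta .
\end{equation}
Apply the construction of Subsection~\ref{s:kick} with $2\ell$ in place of
$\ell$, with $R=b$ and $\cJ=\{j\}$, at the state $x=z(t_2-2t_*)$.

We claim that the orbit avoids $U$ during $[t_1,t_2-2t_*]$. A point of the
orbit in $U$ gives an $e^{-\ell}$-visit to $w$. By assumption, this visit
belongs to the passage of $(i,t_1)$ or to that of $(j,t_2)$. By \eqref{vel},
on both passages the central site moves with a velocity within $\kappa/10$ of
$v_j$. Measure its position relative to $c_j$, in the direction of $v_j$. On
the first passage this is at least $t_*\kappa/2$ for $t\ge t_1$. On the second
it is at most $-t_*\kappa/2$ for $t\le t_2-2t_*$. As $t_*\kappa\gg\delta$, the
claim follows.

Now fix $i,j,t_1,t_2,\ell$. By stationarity we may take $x$ as the initial
point. Let $\cE$ be the event that $\omega\in\Omega_n$, $x$ is regular, the
orbit avoids $U$ as claimed, and \eqref{close} holds. Take $s=0$, and take
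$\xi$ uniform in the ball of radius $\theta\delta^{3/2}$ of the range of
$\Pi_j$. This range has dimension $2b-1\ge5$.

If $(H+G,x)\in\cE$, then $w_i(t_1)$ is the same as for $H$. So $w_j(y)$ lies
in a ball of radius $L^4\eta$ which does not depend on $\xi$. By
Lemma~\ref{kick}, the map $\xi\mapsto w_j(y)$ multiplies distances by at least
$\delta^2$. The probability is therefore at most
$(\eta/\theta\delta^4)^5\le\eta^4$. Lemma~\ref{slide} gives
$\mathbf P(\cE)\le2\eta^4$. There are at most $n^C\eta^{-2}$ choices of
$i,j,t_1,t_2$, and we sum over these and over $\ell$.
\end{proof}

\subsection{No cancellation at a cutting time}

A pair $(j,u)$ is \emph{fresh} if every $e^{-n^{1/4}}$-visit $(i,t)$ to
$w_j(u)$ with $|t-u|\le2n$ satisfies $|t-u|\le\kappa^2$. If $N>R_n$, partition
$\ZZ_N$ into \emph{arcs} with lengths between $R_n/10$ and $R_n/5$. If
$N\le R_n$, take $\ZZ_N$ as the only arc. There are at most $C\nu^2$ arcs. An
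integer $u$ is a \emph{cutting time} if every arc contains a site $j$ such
that $(j,u)$ is fresh.

\begin{lemma}\label{cut}
Outside a $\mathbf P$-negligible event, every cutting time $u\in[0,n)$ of a
regular orbit satisfies
\[
S(-n,n)\ge S(-n,u)+S(u,n)-12NR_n .
\]
\end{lemma}

\begin{proof}
Fix $u$ and a set $\cJ$ with one site in each arc. Let $\cE$ be the event that
$\omega\in\Omega_n$, the orbit is regular, $(j,u)$ is fresh for all $j\in\cJ$,
and the inequality fails. Apply Subsection~\ref{s:kick} at $x=z(u)$, with
$\ell=\lceil\sqrt n\rceil$ and $R=\min(N,R_n)$. We show that
$\mathbf P(\cE)\le CN\delta^{1/4}$. This suffices, since there are at most
$nN^{C\nu^2}$ choices of $u$ and $\cJ$.

\emph{Positivity of $\cQ$.} The intervals $j+I_R$, $j\in\cJ$, cover $\ZZ_N$,
and consecutive ones overlap. Let $g\perp v$ be a unit vector, and let
$\eta=\max_j|\Pi_jg|$. On $j+I_R$, the vector $g$ is within $\eta$ of a
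multiple $t_jv$. Since $|v_i|\ge\kappa$ at every site, consecutive numbers
$t_j$ differ by $O(\eta)$. So $g$ is within $O(\eta)$ of $\RR v$, which forces
$1=O(\eta)$. Hence
\begin{equation}\label{Qinv}
\cQ>0\quad\text{and}\quad\cQ^{-1}=O(\delta^{-1})\qquad\text{on }v^\perp .
\end{equation}

\emph{Fixing the exit point.} Take $\xi$ uniform in the ball of radius
$\theta\delta^{3/2}$ of $v^\perp$, and $s$ independent and uniform in
$[-\theta,\theta]$. With $P$ the projection onto $v^\perp$, put
$\zeta=\cQ^{-1}PJ^{-1}(y-y_0)$. Lemma~\ref{kick} and \eqref{Qinv} give
$\partial_\xi\zeta=1+O(\delta)$ and $\partial_s\zeta=O(\delta^2)$. Thus
$(\xi,s)\mapsto(\zeta,s)$ is injective, its Jacobian is $1+O(\delta)$, and
$|\zeta|\le\theta\delta^{3/2}(1+O(\delta^{1/2}))$. The law of $(\zeta,s)$ is
therefore at most twice the product of a uniform law on a ball and the
uniform law on $[-\theta,\theta]$.

Moreover, $\zeta$ determines $y$. Indeed it determines $y$ modulo
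$\RR\nabla H(x)$, the function $H$ is strictly monotone in this direction
near $x$, and $H(y)=H(x)$. It remains to bound the measure of the bad values
of $s$, for fixed $\omega$, $x$ and $y$.

\emph{The bad values of $s$.} Suppose that $(H+G,x)\in\cE$. By freshness and
the lower bound on the speed, its orbit on $[-n,n]$ meets $U$ only during
$(u,u+2t_*)$. Its past is thus the $H$-orbit of $x$, and its future is the
$H$-orbit of $y$. Let $\widehat M_-$ and $\widehat M_+$ be the corresponding
reduced derivatives. They do not depend on $s$. Their symplectic singular
value decompositions give Lagrangian subspaces $E\subset V_x$ and
$F\subset V_y$ such that
\[
S(\widehat M_+\widehat K\widehat M_-)\ge S(\widehat M_+)+S(\widehat M_-)
+\log\bigl|\det(P_{F^\perp}\widehat K|_E)\bigr| .
\]
Here $E$ is the most expanded image subspace of $\widehat M_-$, and $F$ is the
subspace most contracted by $\widehat M_+$. We have $S(u,u+2t_*)\le1$ and
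$|\log(\theta\delta^{3/2})|\le11R_n$. So the failure of the inequality gives a
unit vector $g\in E$ such that $Kg$ is within $\theta\delta^{3/2}$ of the
isotropic subspace $F\oplus\RR v(y)$.

Let $s,s'$ be two bad values, with matrices $K,K'$ and vectors $g,g'$. Since
$K_0$ is symplectic and $E$ is isotropic, Lemma~\ref{kick} gives
\[
O(\theta\delta^{3/2})=\langle JKg,K'g'\rangle
=(s'-s)\langle\cQ g,g'\rangle+O(\theta\delta^{3/2}).
\]
If $|s-s'|\ge\theta\delta^{1/4}$, then
$\langle\cQ g,g'\rangle=O(\delta^{5/4})$. By \eqref{Qinv}, the vectors attached
to any $N$ such separated values would have a strictly diagonally dominant
Gram matrix for $\cQ$. This is impossible, as $\dim E=N-1$. The bad values
thus have relative measure at most $N\delta^{1/4}$, and Lemma~\ref{slide}
applies.
\end{proof}

Call $\omega$ \emph{good} if, for all $3\le N\le n\nu$ and all $\beta\in\cB$,
the regular orbits which violate Lemma~\ref{double} or Lemma~\ref{cut} have
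Gibbs measure at most $1/n$. These sets of orbits do not depend on $\beta$. On
regular states, two Gibbs densities with $|\beta-\beta'|\le n^{-2}$ have
bounded ratio. Markov's inequality and a union over $N$ and over a grid of
temperatures show that $\omega$ is good with probability at least
$1-n^{-3}$. From now on we fix a good $\omega$.

\subsection{Little growth without cutting times}

The following weight $f(j,u)\in[0,1]$ detects windows which are seldom
repeated nearby:
\[
f(j,u)=\Bigl(1-\frac{Y(j,u)}{\nu^{10}\rho}\Bigr)^+,\qquad
Y(j,u)=\sum_{d(i,j)\le m}\int_{u-m}^{u+m}
\Bigl(2-\frac{|w_i(t)-w_j(u)|}\rho\Bigr)^+dt .
\]

\begin{lemma}\label{weight}
For every $j$ and every integer $u$, one has
$\mu\bigl(f(j,u)\,1_{\{u\text{ is not cutting}\}}\bigr)\le C/\nu$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{rare}
\mu\bigl(f(j,u)>0\text{ and }(j,u)\text{ is not fresh}\bigr)\le\nu^{-8}.
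\end{equation}
Take a regular orbit which satisfies Lemma~\ref{double}, and a pair $(j,u)$
with $|u|\le n$ which is not fresh. Let $k=\lceil40\log_2\nu\rceil$ and
$\ell_i=L^{23i}(L^3\nu+3)$. Since $k\le C\sqrt L$, we have
$\ell_k\le n^{1/4}$. So there are at least two $e^{-\ell_k}$-passages to
$w_j(u)$. Each application of Lemma~\ref{double} turns $p$ passages into at
least $2p-1$. Hence there are at least $\nu^{40}$ passages at distance
$\rho/10$.

Each of these spends a time at least $\rho L^{-4}$ within $\rho/5$ of
$w_j(u)$. The set $\ZZ_N\times[-4n,4n]$ has measure $8Nn$. By taking a maximal
separated set, we see that the windows of all pairs which are not fresh are
covered by $8NnL^4\nu^{-40}/\rho$ balls of radius $\rho/2$.

Divide $\ZZ_N\times[-n,n]$ into at most $C\nu^{21}$ boxes of side at most $m$.
In one box, the pairs with $f>0$ whose windows lie in one such ball have
measure at most $\nu^{10}\rho$, by the definition of $f$. The pairs in
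\eqref{rare} thus occupy a fraction at most $CL^4\nu^{-9}$ of
$\ZZ_N\times[-n,n]$. Stationarity in space and time gives \eqref{rare}.

If $N\le R_n$, no site is fresh at a time which is not cutting, and the lemma
follows from \eqref{rare}. It is also clear if $\mu(f)\le1/\nu$. So assume
that $N>R_n$ and $\mu(f)>1/\nu$.

Compute $f(j,0)$ with the truncated flow, which changes it only on a
negligible set. By \eqref{cone}, $|\nabla_if(j,0)|\le e^{3\Lambda m-d(i,j)}$.
By Lemma~\ref{gibbs}, the covariances at distance greater than $L^3m$ are
negligible. The sum of $f$ over an arc thus has mean at least $R_n/(10\nu)$
and variance at most $CR_nL^3m$. By Chebyshev's inequality, all these sums
exceed $R_n/(20\nu)$, except with probability $CL^3\nu^{-5}$. If they do and
the time is not cutting, then at least $R_n/(20\nu)$ sites have $f>0$ and are
not fresh. By \eqref{rare}, this has probability at most $C\nu^{-5}$.
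\end{proof}

Sample the orbit at the times $u_k=k\nu$, for $0\le k\le m/\nu$. This gives a
vector
\[
X=(z(u_k))_k\in\RR^D,\qquad D=2N(m/\nu+1).
\]
Fix $\lceil N/b\rceil$ sites, including $0$, whose windows cover $\ZZ_N$. A
\emph{sample} is a pair $(j,u_k)$ with $j$ among these sites. It is
\emph{exceptional} if $f(j,u_k)>1/2$ or $|\dot z_j(u_k)|<1/\nu$. Let
$\mathcal G$ be the set of regular orbits for which the fraction of
exceptional samples is at most $\nu^{-1/2}$.

\begin{lemma}\label{code}
The vectors $X$ of the orbits in $\mathcal G$ are covered by $\exp(L^{-3}Nm)$
Euclidean balls of radius $\rho^{1/3}$.
\end{lemma}

\begin{proof}
We encode $X$. The cost of an item is the logarithm of the number of its
possible values. A \emph{piece} is a curve $w_i([l,l+1])$, with $i\in\ZZ_N$ and
$l$ an integer in $[-m,2m)$.

Consider a sample which is not exceptional. The $2\rho$-visits to its window
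have measure at least $\nu^{10}\rho/4$. By \eqref{vel}, the central speed at
these visits is at least $1/(2\nu)$. So they occupy a time at most $C\nu\rho$
in any interval of length $\nu^{-2}$, and at most $C\nu^3\rho$ in one piece.
Hence at least $\nu^6$ pieces pass within $2\rho$ of the window. Select each
piece independently with probability $\nu^{-3}$. With positive probability we
get a dictionary of at most $6Nm\nu^{-3}$ pieces which passes within $2\rho$
of the windows of all these samples.

For each piece in the dictionary, record its initial state to precision
$\rho^2$, on the sites within distance $3L^3\nu$ of its center. By
\eqref{cone}, this determines the parametrized piece up to $\rho$. The total
cost is at most $CNmL^6/\nu$. Record also which samples are exceptional, and
their windows to precision $\rho$. There are at most $CNm/(b\nu)$ samples, so
this costs at most $CNmL^3\nu^{-1/2}$.

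If $b<N$, record for each remaining sample a piece of the dictionary and the
time along it, to precision $\rho^2$. This costs $CL^3\nu$ for each sample, and
$CNmL^{-7}$ in all. Every coordinate of $X$ is now determined up to $C\rho$.

If $b=N$, the times must be recorded more cheaply. In this case each piece is
an orbit segment, by cyclic symmetry. Hence $z(u_k)$ is within $C\rho$, in each
coordinate, of $\Phi^{s_k}d_k$, where $d_k$ is a recorded state and
$s_k\in[0,1]$. For an exceptional sample take $s_k=0$. Record the choice of
$d_k$, each $s_k$ to precision $\kappa^2$, and $s_0$ to precision $\rho$. This
costs $CL^2m/\nu+CL^3\nu$.

Let $z,z'$ be two orbits with the same code, and put $\gamma_k=s_k-s'_k$. Then
$|z(u_k)-z'(u_k+\gamma_k)|\le e^{CL^2}\rho$. Follow both orbits for a time $\nu$
and use the same estimate at $k+1$. Since $e^{\Lambda\nu}\le\rho^{-C/L}$, we
get
\[
|z'(u_{k+1}+\gamma_k)-z'(u_{k+1}+\gamma_{k+1})|\le\rho^{3/4}.
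\]
As $|\gamma_k|\le\kappa^2$ and the speed is at least $\kappa$, it follows that
$|\gamma_{k+1}-\gamma_k|\le2\rho^{3/4}/\kappa$. Summing over $k$, we find
$|X-X'|\le\rho^{1/2}$.
\end{proof}

The last ingredient is the estimate of Yomdin type. It is proved in the
Appendix.

\begin{lemma}\label{volume}
The initial points of the regular orbits with $S(0,m)\ge s$, and with $X$ in a
given ball of radius $\rho^{1/3}$, have Lebesgue measure at most
$\exp(CL^{-3}Nm-s)$.
\end{lemma}

The density of $\mu$ is at most $C^N$. So Lemmas~\ref{code} and~\ref{volume}
give $S(0,m)\le CL^{-3}Nm$ on $\mathcal G$, outside a negligible set. By
Lemma~\ref{weight}, \eqref{slow} and Markov's inequality, the regular orbits
which are not in $\mathcal G$ and have no cutting time in $[0,m]$ have measure
at most $C\nu^{-1/2}$. On them $S(0,m)\le N\Lambda m$. Irregular orbits
contribute a negligible amount, by \eqref{crude} and the Cauchy--Schwarz
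inequality. We conclude that
\begin{equation}\label{dead}
\mu\bigl(S(0,m)\,1_{\{\text{no cutting time in }[0,m]\}}\bigr)\le CL^{-3}Nm .
\end{equation}

\subsection{Conclusion of the proof}\label{s:end}

Let $u$ be the first cutting time in $[0,n)$, or $u=n$ if there is none.
Divide $[0,u]$ into intervals $[km,(k+1)m]$ without cutting times and a
remainder of length at most $m$. By \eqref{dead} and stationarity,
$\mu(S(0,u))\le CL^{-3}Nn$. Lemma~\ref{cut} and the triangle inequality give
\[
S(-n,n)\ge S(-n,0)+S(0,n)-2S(0,u)-12NR_n .
\]
This fails only on irregular orbits, and on a set of regular orbits of measure
at most $1/n$. Taking expectations, we obtain
\begin{equation}\label{step}
h_{N,n}-h_{N,2n}\le CL^{-3}
\end{equation}
for good $\omega$ and $N\le n\nu$. For $N>n\nu$, Proposition~\ref{finite}
compares both terms with their values at size $n\nu$, with an error
$CL^6\nu^{-1/2}$. So \eqref{step} holds for all $N\ge3$ and all $\beta\in\cB$.

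Apply this with $n=2^kT$, $k\ge0$. The hypothesis on $\eps$ gives
$\eps\ge e^{-\nu}$ at each step. The errors sum to at most $C/\log^2T$, and the
exceptional probabilities sum to at most $T^{-2}$. This proves
Theorem~\ref{main}. \qed

\subsection{Proof of Corollary \ref{limit}}

By the Borel--Cantelli lemma, \eqref{rate} holds almost surely for all large
$T$, on each interval of a sequence exhausting $(0,\infty)$. Thus
$h_{N,T}\to h_N$ uniformly in $N$. By Proposition~\ref{finite},
$\lim_Nh_{N,T}$ exists for each $T$. So both iterated limits exist and agree.
Taking $T=\lfloor\sqrt N\rfloor$ gives the rate. It also shows that $h$ is a
locally uniform limit of the functions $h_{N,T}$, which are continuous in
$\beta$.

For (ii), let $\bar S$ be the Birkhoff average of $S(0,T)/(NT)$ under
$\Phi^T$. The triangle inequality gives $\Sigma_N/N\le\bar S$, and the
difference has mean $h_{N,T}-h_N$. Hence
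\[
\mu\bigl|\Sigma_N/N-h_{N,T}\bigr|\le(h_{N,T}-h_N)
+\mu\bigl|S(0,T)/(NT)-h_{N,T}\bigr| .
\]
Let $N\to\infty$, and then $T\to\infty$. \qed

\section{Appendix}

\subsection{Proof of Lemma \ref{gibbs}}

The bound on the density follows from $H\ge-N/4$ and $Z\ge C^{-N}$. The
identity $\mu(\langle z,\nabla H\rangle)=2N/\beta$ and cyclic symmetry give
$\mu(|z_j|^2)\le C$. Under a measure whose potential has Hessian bounded below
by a positive constant, Lipschitz functions have Gaussian tails, with
constants independent of the dimension \cite{BGL}. This gives the exponential
moment. Next, bound the supremum of $e^{c_0|z_j(t)|^2/2}$ over a unit interval
by its initial value plus its total variation. Both have bounded mean, by
stationarity. This proves (i).

For (ii) we use an argument of Helffer--Sj\"ostrand type \cite{HS}. Let
$\gamma=(\gamma_i)$ be a weight whose logarithm is $c_0$-Lipschitz. For small
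$c_0$,
\[
\langle\gamma^2u,\nabla^2H\,u\rangle\ge
\bigl(\tfrac34-2a(\cosh c_0-1)\bigr)|\gamma u|^2\ge\tfrac12|\gamma u|^2 .
\]
So two solutions of $dz=-\nabla H\,dt+\sqrt{2/\beta}\,dB$ with the same noise
approach each other at rate $1/2$ in the norm $|\gamma\,\cdot\,|$. Let $P_t$ be
the semigroup of this equation, and take $\gamma_i=e^{-c_0d(i,j')}$. By
duality, $|\gamma^{-1}\nabla P_tg|\le CKe^{-t/2}$. Also
$|\gamma\nabla f|\le CKe^{-c_0d(j,j')}$. Insert these bounds in
\[
\operatorname{Cov}_\mu(f,g)=\beta^{-1}\int_0^\infty
\mu\bigl(\langle\nabla f,\nabla P_tg\rangle\bigr)\,dt .
\]
This proves (ii). \qed

\subsection{Proof of Proposition \ref{finite}}

By summing along $N,N^2,N^4,\dots$, we may assume that $N'\le N^2$. Put
$L=\lceil\log N\rceil$. Since $h_{N,T}\le C$ by \eqref{crude}, we may also
assume that $N$ is large and $T\le NL^{-12}$. By Lemma~\ref{gibbs}, we may use
the truncated flow.

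We need two properties of $S(M)$. It is $1$-Lipschitz for the trace norm. By
interlacing, a change of rank $k$ changes it by at most $k$ times the
$\log^+$ of the larger of the two norms.

Divide either chain into intervals $I$ of length $l=\lceil\sqrt{NT}\rceil$ and
a remainder. Let $M_I$ be the diagonal blocks of $M=D\Phi^T$. By \eqref{cone},
the entries of $M$ between sites at distance greater than $L^3T$ are smaller
than every negative power of $N$. Apart from these, $M$ differs from
$\bigoplus M_I$ in a fraction at most $C(L^3T/l+l/N)$ of its rows. With
\eqref{hat}, this shows that $S(0,T)$, per site and per unit time, differs
from the average of the numbers $S(M_I)/(lT)$ by at most $CL^5\sqrt{T/N}$.

It remains to compare the means of $S(M_I)$, for $I=I_l$, in the two chains.
Run the two stochastic equations of the previous proof with the same noise on
$I_N$. Their drifts at a site $i\in I_N$, evaluated on the same configuration,
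differ by at most $Ce^{|i|-N/2}$ times one plus the sizes of the four boundary
variables. The contraction, with weight $e^{-c_0|i|}$, therefore gives a
coupling of the two Gibbs measures such that
\[
\mathbb E\sum_{i\in I_N}e^{-2c_0|i|}|z_i-z_i'|^2\le Ce^{-c_0N/2}.
\]
Apply Gronwall's inequality, in the same norm, to the two truncated flows.
Since $\Lambda T=o(N)$, the orbits differ in mean by an amount exponentially
small in $N$, for $|i|\le N/20$ and $0\le t\le T$. By Duhamel's formula and
\eqref{cone}, the same holds for the two matrices $M_I$. This proves the first
assertion.

Now fix $T$. By \eqref{cone} and Lemma~\ref{gibbs}(ii), the covariance of
$S(M_I)$ and $S(M_{I'})$ is exponentially small in $l$ when $I$ and $I'$ are
more than $Cl$ apart. The above average thus has variance at most
$CL^4l/N$, which tends to zero. \qed

\subsection{Proof of Lemma \ref{volume}}

We use the following bound of Basu, Pollack and Roy \cite{BPR}. Suppose that
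an algebraic set in $\RR^k$ has dimension $k'$ and is defined by polynomials
of degree at most $g$. Then $p$ polynomials of degree at most $g$ realize on
it at most
\begin{equation}\label{bpr}
\sum_{j\le k'}\binom pj4^j\,g(2g-1)^{k-1}
\end{equation}
sign conditions.

The vectors $X=(x_k)$ are zeros of the map
\[
\cF:\RR^D\to\RR^{D-2N},\qquad\cF(X)=(x_{k+1}-\Phi^\nu x_k)_k,
\]
defined with the truncated flow. Let $r=L^6$. By \eqref{smooth}, the
derivatives of the vector field of orders $2\le k\le r$ are at most
$e^{Ck\nu}$. A dilation by $e^{C'\nu}$ makes them at most one. The variational
equations are then majorized by those of $\dot u=\Lambda(e^u-1)$ at $u=0$. It
follows that
\[
\|D^k\cF\|\le k!\,B^k\quad(1\le k\le r),\qquad B=e^{CL^2\nu}\le\rho^{-1/30}.
\]

Deleting the first $2N$ columns of $D\cF$ leaves a unipotent matrix. So the
product of the singular values of $D\cF$ is at least one. Each of them is at
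most $2e^{\Lambda\nu}$. Hence $\sum\log^+(1/\sigma_i)\le CL^2Nm$. For
$\delta\le\rho^{1/3}$, the number of singular values below $\delta^{r/10}$ is
therefore at most
\[
k_\delta=\Bigl\lfloor\frac{CL^{-4}Nm}{\log(1/\delta)}\Bigr\rfloor .
\]
Put $k_0=D-2N-k_\delta$, which is positive.

\emph{One refinement step.} We claim that the zeros of $\cF$ in a ball of
radius $\delta\le\rho^{1/3}$ are covered by $\delta^{-2N}\exp(CL^{-4}Nm)$ balls
of radius $\delta^2$.

Let $P$ be the Taylor polynomial of $\cF$ of degree $r-1$ at the center. On
the doubled ball, $P-\cF$ and its first derivative are at most $\delta^{r/2}$,
and $\|D^2P\|\le\delta^{-1}$. Let $X$ be a zero of $\cF$ in the ball. Some
$k_0\times k_0$ submatrix of $D\cF(X)$ has smallest singular value at least
$\delta^{r/10}D^{-2}$. To see this, note that in a matrix with $k_0$
orthonormal columns and at most $D$ rows, a square submatrix with the largest
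absolute determinant has an inverse of norm at most $D$, by Cramer's rule.
Apply this to the leading singular vectors to select first the columns and
then the rows.

Let $\mathcal I$ be the selected rows, and let $\Delta$ be the corresponding
minor of $DP$. The submatrix of $DP(X)$ has an inverse of norm at most
$\delta^{-r/9}$. Newton's method in the selected variables gives a point within
$\delta^3$ of $X$ at which $P_{\mathcal I}=0$ and $\Delta\ne0$.

The set $\{P_{\mathcal I}=0,\ t\Delta=1\}\subset\RR^{D+1}$ is algebraic, of
dimension $2N+k_\delta$, with equations of degree at most $rD$. Apply
\eqref{bpr} to the hyperplanes of a grid of mesh $\delta^2/D$ which meet the
doubled ball. There are at most $5D^2/\delta$ of them. The projection of the
set thus meets at most $\delta^{-2N-k_\delta}e^{CDL}$ cells of the grid in
that ball. There are at most $4^D$ choices of rows and columns. Since
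$DL\le CNmL/\nu$, the claim follows.

\emph{Iteration.} After at most $3L$ steps the radius satisfies
$\delta\le e^{-n^2}$. The number of balls is then at most
$\delta^{-2N}\exp(CL^{-3}Nm)$. Let $x,x'$ be the initial points of two orbits
whose vectors lie in the same final ball, and suppose that $S(0,m)\ge s$ for
the first. Since $\|D^2\Phi^m\|\le e^{C\Lambda m}$, we have
\[
|x'-x|\le2\delta,\qquad|D\Phi^m(x)(x'-x)|\le3\delta .
\]
By \eqref{hat}, such points $x'$ have volume at most $(6\delta)^{2N}e^{-s}$.
Summing over the balls proves the lemma. \qed

\begin{thebibliography}{99}\small

\bibitem{BGL} D. Bakry, I. Gentil, M. Ledoux, \emph{Analysis and Geometry of
Markov Diffusion Operators}, Springer, 2014.

\bibitem{BPR} S. Basu, R. Pollack, M.-F. Roy, On the Betti numbers of sign
conditions, \emph{Proc. Amer. Math. Soc.} 133 (2005), 965--974.

\bibitem{BT} P. Berger, D. Turaev, On Herman's positive entropy conjecture,
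\emph{Adv. Math.} 349 (2019).

\bibitem{BXY} A. Blumenthal, J. Xue, L.-S. Young, Lyapunov exponents for
random perturbations of some area-preserving maps including the standard map,
\emph{Ann. of Math.} 185 (2017).

\bibitem{CM} A. Carati, A. Maiocchi, Exponentially long stability times for a
nonlinear lattice in the thermodynamic limit, \emph{Comm. Math. Phys.} 314
(2012).

\bibitem{DK} K. Drach, V. Kaloshin, Prevalence of sparsity for negatively
curved metrics, arXiv:2610.12351.

\bibitem{GPP} A. Giorgilli, S. Paleari, T. Penati, An extensive adiabatic
invariant for the Klein--Gordon model in the thermodynamic limit, \emph{Ann.
Henri Poincar\'e} 16 (2015).

\bibitem{HS} B. Helffer, J. Sj\"ostrand, On the correlation for Kac-like
models in the convex case, \emph{J. Stat. Phys.} 74 (1994).

\bibitem{KH} V. Kaloshin, B. Hunt, Stretched exponential estimates on growth
of the number of periodic points for prevalent diffeomorphisms I, \emph{Ann.
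of Math.} 165 (2007).

\bibitem{Kn} O. Knill, The problem of positive Kolmogorov--Sinai entropy for
the Standard map, arXiv:math/9908014.

\bibitem{Ko} O. Kozlovski, An integral formula for topological entropy of
$C^\infty$ maps, \emph{Ergodic Theory Dynam. Systems} 18 (1998).

\bibitem{LPR} R. Livi, A. Politi, S. Ruffo, Distribution of characteristic
exponents in the thermodynamic limit, \emph{J. Phys. A} 19 (1986).

\bibitem{Ne} C. M. Newman, The distribution of Lyapunov exponents: exact
results for random matrices, \emph{Comm. Math. Phys.} 103 (1986).

\bibitem{OA} OpenAI, Positive metric entropy for the standard map at large
parameters, preprint (2026), github.com/openai/math.

\bibitem{PP} S. Paleari, T. Penati, An extensive resonant normal form for an
arbitrary large Klein--Gordon model, \emph{Ann. Mat. Pura Appl.} 195 (2016).

\bibitem{Pe} Ya. B. Pesin, Characteristic Lyapunov exponents and smooth
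ergodic theory, \emph{Russian Math. Surveys} 32 (1977).

\bibitem{Ru} D. Ruelle, Large volume limit of the distribution of
characteristic exponents in turbulence, \emph{Comm. Math. Phys.} 87 (1982).

\bibitem{Si} Ya. G. Sinai, A remark concerning the thermodynamical limit of
the Lyapunov spectrum, \emph{Internat. J. Bifur. Chaos} 6 (1996).

\bibitem{Sl} S. Slijep\v cevi\'c, Positivity of metric entropy of the standard
map at large parameters, arXiv:2611.09361.

\bibitem{TK} S. T\u anase-Nicola, J. Kurchan, Statistical-mechanical
formulation of Lyapunov exponents, arXiv:cond-mat/0210380.

\bibitem{TL} D. Tang, Z. Li, Generic ergodicity of volume-preserving $C^1$
diffeomorphisms, arXiv:2612.44215.

\bibitem{We} F. Wegner, Bounds on the density of states in disordered
systems, \emph{Z. Phys. B} 44 (1981).

\bibitem{Yo} Y. Yomdin, Volume growth and entropy, \emph{Israel J. Math.} 57
(1987).

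\bibitem{ZL} J. Ziv, A. Lempel, A universal algorithm for sequential data
compression, \emph{IEEE Trans. Inform. Theory} 23 (1977).

\end{thebibliography}
\end{document}
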